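\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notations}[theorem]{Notations}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Asymptotic stability of ground states for the fractional Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\in\{2,3,4\}$ and $\frac{p-1}{2}<\alpha<2$. The ground state of $(-\Delta)^{\alpha/2}Q+Q=Q^p$ on the line generates the solitary waves of
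\[
\partial_tu=\partial_x\big((-\Delta)^{\alpha/2}u-u^p\big).
\]
For $p=2$ and every $\frac79\leq\alpha<2$, we prove that these waves are asymptotically stable under perturbations in the energy space. This range contains the whole family between the Benjamin--Ono and Korteweg--de Vries equations. In the rest of the mass-subcritical range, we prove the same result for all $\alpha$ outside a discrete set. The main obstacle is that $Q$ is neither explicit nor log-concave, so the known ways of excluding embedded eigenvalues of the linearized flow are unavailable. We exclude them using the Morse index of $Q$, scaling identities and analytic continuation in $\alpha$. The nonlinear argument is direct and gives a bound, integrated over all time, for the perturbation near the wave.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\in\{2,3,4\}$, $0<s<1$ and $\alpha=2s$. We consider the fractional Korteweg--de Vries equation
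\begin{equation}\label{eq:kdv}
\partial_tu=\partial_x\big(|D|^\alpha u-u^p\big)\quad\text{in }[0,T)\times\R,
\end{equation}
where $u$ is real-valued, $D=-i\partial_x$ and $|D|^\alpha=(-\Delta)^s$. For $p=2$, the value $\alpha=1$ gives the Benjamin--Ono equation and the endpoint $\alpha=2$ gives the Korteweg--de Vries equation. If $Q$ is the even positive ground state of the stationary fractional Schr\"odinger equation
\begin{equation}\label{eq:Q}
(-\Delta)^sQ+Q=Q^p\quad\text{in }\R,
\end{equation}
then $Q_c(x-ct)$, with $Q_c(x)=c^{1/(p-1)}Q(c^{1/\alpha}x)$, solves \eqref{eq:kdv} for every $c>0$.

The stationary theory is by now well developed. Uniqueness and nondegeneracy of ground states were proved by Frank and Lenzmann \cite{FL} and, in all dimensions, by Frank, Lenzmann and Silvestre \cite{FLS}. On the line, they extend to all positive solutions \cite{FW,JZZ}. An, Peng and Zhong \cite{APZ} recently obtained both properties for ground states with the logarithmic nonlinearity. Like \cite{FL}, they give the stability and long-time behavior of solitary waves as the reason for seeking them, referring among others to the works \cite{W87,KMR} on equations of type \eqref{eq:kdv}.

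Nondegeneracy does yield orbital stability in the mass-subcritical range $\alpha>\frac{p-1}{2}$, see \cite{W87,BSS,LPS,Angulo}. It does not decide whether a nearby solution converges to a solitary wave. That question, asymptotic stability, is the subject of this paper.

For $\alpha=2$, Pego and Weinstein \cite{PW} proved asymptotic stability in exponentially weighted spaces, for the Korteweg--de Vries equation and for subcritical powers outside a possible finite set. Martel and Merle \cite{MM01,MM08} proved it in the energy space. The linear rigidity theorem behind their result was established for all powers by Martel \cite{Martel}, through a virial identity for a dual equation with the increasing weight $-Q'/Q$.

For $\alpha<2$, the ground state decays algebraically and this weight is not monotone. Kenig and Martel \cite{KM} treated the Benjamin--Ono equation with the weight $x$, using the explicit spectral resolution of the linearized operator. Kenig, Martel and Robbiano \cite{KMR} obtained linear rigidity for the mass-critical equation when $\alpha$ is close to $2$, by perturbation. Eychenne \cite{Ey} constructed multi-solitons for $p=2$ and $\frac12<\alpha<2$. As far as we know, asymptotic stability for $\alpha<2$ has been proved only for the Benjamin--Ono equation.

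We now fix the terms used in the statements. Set
\[
A(u)=\int_\R\big||D|^su\big|^2\dd x,\quad B(u)=\int_\R|u|^2\dd x,\quad \|u\|_{H^s}^2=A(u)+B(u).
\]
We call $u\in C([0,T);H^s)$ an \emph{admissible solution} if, for every $T'<T$, it is the limit in $C([0,T'];H^s)$ of solutions of \eqref{eq:kdv} belonging to $C([0,T'];H^\infty)$. For $\alpha$ in $I_p=(\frac{p-1}{2},2]$, let
\[
V=pQ^{p-1},\quad L=|D|^\alpha+1-V,\quad \Lambda Q=\partial_cQ_c\big|_{c=1}=\frac{Q}{p-1}+\frac{xQ'}{\alpha}.
\]
The linearized flow is generated by $\partial_xL$, whose essential spectrum is the imaginary axis. Define
\[
Z_p=\big\{\alpha\in I_p:\ \partial_xLy=i\omega y\ \text{ for some }\omega>0\text{ and }0\neq y\in L^2(\R;\mathbb C)\big\}.
\]
The first theorem concerns these embedded eigenvalues.

\begin{theorem}\label{thm:spec}
Let $p\in\{2,3,4\}$.
\begin{enumerate}
\item $Z_2\cap[\frac79,2]=\emptyset$.
\item For every $\alpha_0>\frac{p-1}{2}$, the set $Z_p\cap[\alpha_0,2]$ is finite.
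\end{enumerate}
\end{theorem}

The second theorem shows that they are the only possible obstruction to asymptotic stability.

\begin{theorem}\label{thm:main}
Let $p\in\{2,3,4\}$ and $\alpha\in(\frac{p-1}{2},2)\setminus Z_p$. In particular, one may take $p=2$ and any $\alpha\in[\frac79,2)$. For every $\beta\in(0,1)$ there exist $\delta_0,C>0$ with the following property. Let $u$ be an admissible solution on $[0,T)$, $0<T\leq\infty$, with $\delta=\|u(0)-Q\|_{H^s}\leq\delta_0$. Then there are $C^1$ functions $c(t)$ and $\rho(t)$ such that $\eps(t,x)=u(t,x+\rho(t))-Q_{c(t)}(x)$ satisfies
\begin{equation}\label{eq:main}
\sup_{t<T}\big(\|\eps(t)\|_{H^s}+|c(t)-1|\big)\leq C\delta,\quad
\int_0^T\Big(\int_\R\frac{\eps(t,x)^2}{(1+|x|)^{1+\alpha}}\dd x+|\dot c(t)|\Big)\dd t\leq C\delta^2.
\end{equation}
If $T=\infty$, there is $c_+>0$ such that, as $t\to\infty$, we have $c(t)\to c_+$, $\dot\rho(t)\to c_+$ and
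\begin{equation}\label{eq:conv}
u(t,\cdot+\rho(t))\rightharpoonup Q_{c_+}\ \text{ in }H^s(\R),\quad
\big\|u(t)-Q_{c_+}(\cdot-\rho(t))\big\|_{L^2(x>\beta t)}\to0.
\end{equation}
\end{theorem}

For $p=2$, every datum in $H^s$ generates a global admissible solution when $1<\alpha<2$ \cite{HIKK}, when $\alpha=1$ \cite{IK}, and when $\frac67<\alpha<1$ \cite{MPV}. By scaling, we obtain a statement with no spectral or existence hypothesis.

\begin{corollary}\label{cor:main}
Let $p=2$, $\frac67<\alpha<2$ and $0<\beta<c_0$. If $u(0)$ is sufficiently close to $Q_{c_0}$ in $H^{\alpha/2}(\R)$, then the global solution of \eqref{eq:kdv} satisfies \eqref{eq:conv} for some $c_+$ close to $c_0$ and some $C^1$ function $\rho$ with $\dot\rho(t)\to c_+$.
\end{corollary}

The convergence \eqref{eq:conv} is of the kind obtained in \cite{KM} for $\alpha=1$. The compactness method used there does not give the second bound in \eqref{eq:main}. Two points are left open. We do not show that $Z_p$ is empty, and the number $\frac79$ comes from the method. We also prove no new well-posedness result, so outside the range of Corollary \ref{cor:main} the convergence applies to those admissible solutions which exist globally.

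Let us outline the proof. As in \cite{Martel,KM}, an eigenfunction $y$ gives a dual eigenfunction $v=Ly$. It is orthogonal to $\Lambda Q$ and is a null vector of the virial form
\begin{equation}\label{eq:b}
\fb(v)=\la Lv,v\ra+\alpha A(v)+\int_\R|xV'||v|^2\dd x.
\end{equation}
The logarithmic problem of \cite{APZ} suggests how to proceed. There $LQ=-Q$, so $Q$ itself plays the role of $\Lambda Q$. Moreover $L\geq0$ on $Q^\perp$, so the form is positive under the constraint with no further knowledge of $Q$. For a power, the constraint contains the extra term $xQ'$. When $p=2$, this term is a multiple of the weight in the last integral of \eqref{eq:b}, and its integral is known because $\int Q=\int Q^2$. The Cauchy--Schwarz inequality then reduces Theorem \ref{thm:spec}-(1) to the sign of a cubic polynomial in $\alpha$.

For Theorem \ref{thm:spec}-(2), we follow the continuation strategy of \cite{PW}. Their Evans function comes from an ordinary differential equation. We replace it by a Fredholm determinant, continued across the spectrum by complex dilation \cite{AC}, and identify its real zeros by an argument of Agmon \cite{Ag}.

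For Theorem \ref{thm:main}, a weighted mass identity controls the perturbation on a large scale in terms of a weak local norm. A resolvent estimate, applied after a logarithmic cutoff, bounds that norm by a small multiple of the large-scale quantity. This use of two scales is in the spirit of Kowalczyk, Martel and Mu\~noz \cite{KMM}, and of Cuccagna and Maeda \cite{CM}, who combine virial and smoothing estimates.

\medskip
\textbf{Plan of the paper}. Section \ref{sec:pre} recalls the properties of $Q$ and derives the virial identities. Theorem \ref{thm:spec} is proved in Section \ref{sec:spec}. Section \ref{sec:lin} contains the resolvent and cutoff estimates, which are applied in Section \ref{sec:nonlin} to prove Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:pre}

This section gathers the facts about $Q$ and $L$ that we need, together with a weighted identity for $\partial_x|D|^\alpha$. We always assume $\alpha\in I_p$, so that $\alpha>\frac12$.

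\begin{notations}
We write $\la f,g\ra=\int_\R f\bar g$, $\|f\|=\|f\|_{L^2}$ and $\la x\ra=(1+x^2)^{1/2}$. The quadratic form of $L$ on $H^s$ is $\fq$. Quadratic forms are extended to complex functions by adding their values on the real and imaginary parts. For $R\geq1$, set
\[
w_R(x)=\la x/R\ra^{-1-\alpha},\quad w=w_1,\quad \varphi_R(x)=\int_0^xw_R,\quad
\cN_R(f)=\sum_{n\in\mathbb Z}w_R(n)\|f\|_{H^s(n,n+1)}^2.
\]
Constants may depend on $p$ and $\alpha$. Further dependence is shown by subscripts.
\end{notations}

Note that $\cN_1\leq\cN_R\leq C\|\cdot\|_{H^s}^2$. Since $s>\frac{p-1}{4}$, the space $H^s(0,1)$ embeds compactly in $L^{p+1}(0,1)$. Summing over unit intervals gives
\begin{equation}\label{eq:sob}
\int_\R w_R|f|^k\dd x\leq C\|f\|_{H^s}^{k-2}\cN_R(f)\quad\text{for }2\leq k\leq p+1.
\end{equation}

\subsection{Ground states and the linearized operator}

\begin{proposition}\label{prop:known}
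Equation \eqref{eq:Q} has exactly one even, nonnegative, nontrivial solution $Q\in H^s$ for which $L$ has Morse index one. It is positive and decreasing on $(0,\infty)$, and $\ker L=\operatorname{span}\{Q'\}$. Moreover, $Q\in H^\infty$ and
\begin{equation}\label{eq:decay}
|xQ'(x)|+|Q^{(j)}(x)|\leq C_jw(x)\quad\text{for every }j\geq0.
\end{equation}
\end{proposition}

\begin{proof}
The case $\alpha=2$ is classical. For $\alpha<2$, uniqueness and nondegeneracy are \cite[Theorems 3 and 4]{FLS}. Existence, positivity, monotonicity, $Q\in H^{\alpha+1}$ and $Q+|xQ'|\leq Cw$ are in \cite[Proposition 1.1]{FL}. Since $p$ is an integer, iterating the equation gives $Q\in H^\infty$.

The kernel of $(1+|D|^\alpha)^{-1}$ is integrable and is $O(|x|^{-1-\alpha})$ at infinity \cite[Appendix C]{FLS}, so this operator preserves the bound $O(w)$. Each term of $(Q^p)^{(j)}$ is a product of bounded factors, one of which has order less than $j$. Hence \eqref{eq:decay} follows by induction.
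\end{proof}

In particular, $xQ'\in H^\infty$. Differentiating \eqref{eq:Q} and its rescalings, we find
\begin{equation}\label{eq:id}
L(xQ')=\alpha|D|^\alpha Q,\quad L\Lambda Q=-Q,\quad LQ''=V'Q',\quad
\la Q,\Lambda Q\ra=\Big(\frac1{p-1}-\frac1{2\alpha}\Big)B(Q)>0.
\end{equation}
The next lemma is a standard consequence of the Morse index, compare \cite{W85}.

\begin{lemma}\label{lem:index}
Let $z\in H^\infty$ be real with $\fq(z)<0$. Then every real $v\in H^s$ satisfies
\begin{equation}\label{eq:index}
\fq(v)\geq\frac{\la Lz,v\ra^2}{\fq(z)}.
\end{equation}
Moreover, there is $\kappa_0>0$ such that $\fq(v)\geq\kappa_0\|v\|_{H^s}^2$ whenever $v\perp Q$ and $v\perp Q'$.
\end{lemma}

\begin{proof}
Write $v=tz+h$ with $t=\la Lz,v\ra/\fq(z)$, so that $\la Lz,h\ra=0$. If $\fq(h)<0$, then $\fq$ is negative definite on the plane spanned by $z$ and $h$, which is impossible. Thus $\fq(v)\geq t^2\fq(z)$, which is \eqref{eq:index}.

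Taking $z=\Lambda Q$ gives $\fq\geq0$ on $Q^\perp$. If $v\perp Q$ and $\fq(v)=0$, then $Lv$ is a multiple of $Q$, so $v\in\operatorname{span}\{\Lambda Q,Q'\}$. By \eqref{eq:id}, $v$ is a multiple of $Q'$. Coercivity follows because $\fq$ is a compact perturbation of $\|\cdot\|_{H^s}^2$.
\end{proof}

\begin{lemma}\label{lem:eig}
Let $\omega\in\mathbb C\setminus\{0\}$, and let $y\neq0$ belong to some $H^{-k}$ and solve $\partial_xLy=i\omega y$. Then $y\in H^\infty$, $\omega$ is real and $\alpha\in Z_p$. The function $v=Ly$ is nonzero and satisfies
\begin{equation}\label{eq:dual}
L\partial_xv=i\omega v,\quad \la v,\Lambda Q\ra=0.
\end{equation}
\end{lemma}

\begin{proof}
The equation expresses $\partial_x|D|^\alpha y$ through terms of order at most one, so $y\in H^\infty$ by iteration. Since $i\omega\la y,Q\ra=-\la y,LQ'\ra=0$, we have $y\perp Q$, and \eqref{eq:dual} follows from \eqref{eq:id}. Also $v'=i\omega y\neq0$, so $y$ is not a multiple of $Q'$, and $\fq(y)>0$ by Lemma \ref{lem:index}. Finally, $i\omega\fq(y)=\la v',v\ra$ is purely imaginary, so $\omega$ is real. If $\omega<0$, we replace $y$ by $\bar y$ to see that $\alpha\in Z_p$.
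\end{proof}

\subsection{Virial identities}

Let $\alpha<2$, and let $J(x)=c_\alpha|x|^{-1-\alpha}$ be the kernel for which $A(f)=\frac12\iint J(x-y)|f(x)-f(y)|^2\dd x\dd y$. Weighted estimates of the following type appear in \cite{KM,KMR,Ey}. We use an exact formula.

\begin{lemma}\label{lem:virial}
Let $R\geq1$, let $\varphi'=w_R$, and let $f\in H^3$ be real. Then
\begin{equation}\label{eq:virial}
2\int\varphi f\,\partial_x|D|^\alpha f
=-\frac{1+\alpha}{2}\iint J(x-y)\frac{\varphi(x)-\varphi(y)}{x-y}\big(f(x)-f(y)\big)^2-\int f^2|D|^\alpha w_R.
\end{equation}
As $R\to\infty$, this quantity tends to $-(1+\alpha)A(f)$. Moreover, there is $\kappa_1>0$ such that, for every $\nu\in(0,1]$ and all $R$ larger than some $R_\nu$,
\begin{equation}\label{eq:smooth}
2\int\varphi f\,\partial_x|D|^\alpha f-\nu\int w_Rf^2\leq-\kappa_1\nu\,\cN_R(f).
\end{equation}
\end{lemma}

\begin{proof}
By density, take $f\in C_c^\infty$. Write $[g]=g(x)-g(y)$, $\{g\}=\frac12(g(x)+g(y))$ and $J=J(x-y)$. The left-hand side of \eqref{eq:virial} is
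\[
\iint J[\varphi f][f']=\iint J\big(\{\varphi\}[f]+[\varphi]\{f\}\big)(\partial_x+\partial_y)[f].
\]
Since $(\partial_x+\partial_y)J=0$, integration by parts turns it into
\[
-\frac12\iint J\{w_R\}[f]^2-\frac12\iint J[w_R][f^2]-\iint J[\varphi]\{f'\}[f].
\]
The second term is $-\int f^2|D|^\alpha w_R$. In the third we use $\{f'\}[f]=\frac14(\partial_x-\partial_y)[f]^2$ and integrate by parts again. The diagonal does not contribute, because $J[\varphi][f]^2=O(|x-y|^{2-\alpha})$. The third term becomes $\frac12\iint(J'[\varphi]+J\{w_R\})[f]^2$, and \eqref{eq:virial} follows from $xJ'(x)=-(1+\alpha)J(x)$.

Next, $\big||D|^\alpha w\big|\leq Cw$. Indeed, for $|x|\geq1$, the part $|y-x|\leq|x|/2$ of the singular integral is $O(|x|^{-1-2\alpha})$ by Taylor's formula. The remaining part is $O(|x|^{-1-\alpha})$ because $w\in L^1$. By scaling, $\big||D|^\alpha w_R\big|\leq CR^{-\alpha}w_R$.

The difference quotient of $\varphi$ lies in $[0,1]$ and tends to $1$ as $R\to\infty$, which gives the limit. For $x,y\in(n,n+1)$ it is comparable to $w_R(n)$, uniformly in $R\geq1$. Choosing $R_\nu$ with $CR_\nu^{-\alpha}\leq\nu/2$ gives \eqref{eq:smooth}.
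\end{proof}

\begin{corollary}\label{cor:null}
Let $\alpha<2$ and $\omega\in\R$. If $v\in H^\infty$ solves $L\partial_xv=i\omega v$, then $\fb(v)=0$.
\end{corollary}

\begin{proof}
We have $2\re\la L\partial_xv,\varphi_Rv\ra=0$. Apply Lemma \ref{lem:virial} to $\re v$ and $\im v$, and integrate the local terms by parts. Letting $R\to\infty$, with $|\varphi_RV'|\leq|xV'|$, we obtain
\begin{equation}\label{eq:null}
(1+\alpha)A(v)+B(v)-\int(xV)'|v|^2=0.
\end{equation}
Since $xV'\leq0$, the left-hand side is $\fb(v)$.
\end{proof}

\section{Absence of embedded eigenvalues}\label{sec:spec}

We first treat the quadratic equation by showing that the virial form is positive. We then study how $Z_p$ depends on $\alpha$.

\subsection{The quadratic equation}

\begin{proposition}\label{prop:pos}
Let $p=2$ and $\frac79\leq\alpha\leq2$. There is $\kappa_2>0$ such that $\fb(v)\geq\kappa_2A(v)$ for all $v\in H^s$ with $v\perp\Lambda Q$.
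\end{proposition}

\begin{proof}
We may assume that $v$ is real. Set $M=B(Q)$. Evaluating the Fourier transform of \eqref{eq:Q} at the origin gives $\int Q=M$. Hence
\begin{equation}\label{eq:ints}
\int|xQ'|=M,\quad \la Q,xQ'\ra=-\frac M2,\quad \la|D|^\alpha Q,xQ'\ra=\frac{\alpha-1}{2}A(Q),
\end{equation}
where the last identity follows by scaling. Testing \eqref{eq:Q} with $Q$ and with $xQ'$ gives
\[
\frac{\alpha-1}{2}A(Q)-\frac M2=-\frac13\big(A(Q)+M\big),\quad\text{that is,}\quad A(Q)=\frac{M}{3\alpha-1}.
\]

Put
\[
k=\frac{\alpha(3\alpha-1)}{\alpha+1},\quad z=-\alpha\Lambda Q+\frac k\alpha xQ'.
\]
By \eqref{eq:id} and \eqref{eq:ints},
\[
Lz=\alpha Q+k|D|^\alpha Q,\quad
\fq(z)=-\alpha\Big(\alpha-\frac12\Big)M-kM+\frac{\alpha-1}{2\alpha}k^2A(Q).
\]
The constraint on $v$ reads $\alpha\la Q,v\ra=\int|xQ'|v$. Therefore
\[
\la Lz,v\ra=\int|xQ'|v+k\la|D|^\alpha Q,v\ra.
\]
Since $V=2Q$, we have $\fb=\fq+\mathfrak r$ with $\mathfrak r(v)=2\int|xQ'|v^2+\alpha A(v)$. The Cauchy--Schwarz inequality and \eqref{eq:ints} give
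\[
\la Lz,v\ra^2\leq\Gamma\,\mathfrak r(v),\quad\text{where }\Gamma=\frac M2+\frac{k^2}{\alpha}A(Q).
\]
Inserting the values of $k$ and $A(Q)$, we find
\[
\frac{\fq(z)+\Gamma}{M}=\frac12-\alpha\Big(\alpha-\frac12\Big)-\frac k2
=-\frac{2\alpha^3+4\alpha^2-3\alpha-1}{2(\alpha+1)}.
\]
The cubic polynomial is increasing on $[\frac12,2]$ and equals $\frac{20}{729}$ at $\alpha=\frac79$. Hence $\fq(z)<-\Gamma<0$. By \eqref{eq:index},
\[
\fb(v)\geq\Big(1-\frac{\Gamma}{|\fq(z)|}\Big)\mathfrak r(v)\geq\Big(1-\frac{\Gamma}{|\fq(z)|}\Big)\alpha A(v).\qedhere
\]
\end{proof}

At the local endpoint we recall the argument of \cite{Martel}.

\begin{lemma}\label{lem:two}
For $p\in\{2,3,4\}$, we have $2\notin Z_p$.
\end{lemma}

\begin{proof}
For $\alpha=2$, the function $g=-Q'/Q=\tanh(\frac{p-1}{2}x)$ is bounded and $g'>0$. The equation $L(gQ)=0$ reads $g''-3gg'+g^3=(1-V)g$. Using it, integration by parts gives
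\[
2\re\la L\partial_xv,gv\ra=-3\int g'|v'+gv|^2\quad\text{for }v\in H^\infty.
\]
For $v$ as in Lemma \ref{lem:eig}, the left-hand side vanishes. Then $v$ is a nonzero multiple of $Q$, which contradicts $v\perp\Lambda Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}-(1)]
By Lemma \ref{lem:two}, it suffices to consider $\alpha\in[\frac79,2)$. If $\alpha\in Z_2$, Lemma \ref{lem:eig} and Corollary \ref{cor:null} give $0\neq v\perp\Lambda Q$ with $\fb(v)=0$. This contradicts Proposition \ref{prop:pos}.
\end{proof}

\subsection{Dependence on the dispersion}

We write $Q[\alpha]$ when the dependence on $\alpha$ matters.

\begin{lemma}\label{lem:analytic}
Let $\alpha_*\in I_p$. There is a holomorphic map $(\alpha,\theta)\mapsto U_{\alpha,\theta}\in H^2(\R;\mathbb C)$, defined near $(\alpha_*,0)\in\mathbb C^2$, such that $U_{\alpha,\theta}(x)=Q[\alpha](e^{-\theta}x)$ for real $\theta$ and real $\alpha\leq2$. In particular, $Q$ and $xQ'$ depend continuously on $\alpha\in I_p$ in $H^2$.
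\end{lemma}

\begin{proof}
For $(\alpha,\theta)$ near $(\alpha_*,0)$, we have $|1+e^{\alpha\theta}|\xi|^\alpha|\geq\frac12$ for all $\xi\in\R$. Indeed, if the second summand has modulus in $[\frac12,2]$, then $\log|\xi|$ is bounded and the summand has small argument. Hence
\[
U\mapsto U-(1+e^{\alpha\theta}|D|^\alpha)^{-1}U^p
\]
is a holomorphic family of maps on the algebra of even functions in $H^2$. Its derivative at $Q[\alpha_*]$, for $(\alpha,\theta)=(\alpha_*,0)$, is a compact perturbation of the identity. It is injective because $Q'$ is odd. The implicit function theorem gives a locally unique zero $U_{\alpha,\theta}$. For real parameters, uniqueness shows that it is real and that $U_{\alpha,\theta}=U_{\alpha,0}(e^{-\theta}\cdot)$.

It remains to identify $U=U_{\alpha,0}\in H^\infty$ for real $\alpha<2$. The compact self-adjoint operator
\[
(1+|D|^\alpha)^{-1/2}U^{p-1}(1+|D|^\alpha)^{-1/2}
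\]
is norm continuous in $\alpha$. It has the eigenvalues $1$ and $1/p$, which come from $U$ and $U'$. At $\alpha_*$ these are the two largest eigenvalues and are simple, by Proposition \ref{prop:known}. The same is therefore true for nearby $\alpha$.

Thus the linearized operator at $U$ has Morse index one, and $U$ maximizes $\int U^{p-1}h^2/\|h\|_{H^s}^2$ over $h\neq0$. Since $A(|h|)<A(h)$ when $h$ changes sign, $U$ has one sign, and $U\geq0$ by proximity to $Q[\alpha_*]$. Proposition \ref{prop:known} gives $U=Q[\alpha]$. The last assertion follows by differentiating in $\theta$.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $\alpha_n\in Z_p$ converge to $\alpha_*\in I_p$, and let $i\omega_n$, with $\omega_n>0$, be corresponding eigenvalues. Then $\alpha_*\in Z_p$, and a subsequence of $\omega_n$ converges to some $\omega_*>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:two}, $\alpha_n<2$. Let $v_n$ solve \eqref{eq:dual} with $\|v_n\|=1$. By \eqref{eq:null}, the sequence $v_n$ is bounded in $H^{1/4}$ and $\int(xV_n)'|v_n|^2\geq1$. By Lemma \ref{lem:analytic}, $(xV_n)'$ converges uniformly to a function vanishing at infinity. Hence a subsequence of $v_n$ converges weakly to some $v\neq0$.

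Testing \eqref{eq:dual} with a function $h\in C_c^\infty$ such that $\la v,h\ra\neq0$ shows that $\omega_n$ is bounded. Along a subsequence, $\omega_n\to\omega_*\geq0$, and $v$ solves \eqref{eq:dual} at $(\alpha_*,\omega_*)$. If $\omega_*=0$, then $v'\in\ker L$, so $v$ is a multiple of $Q$, contradicting $v\perp\Lambda Q$. Thus $\omega_*>0$, and Lemma \ref{lem:eig} applies to $y=v'$.
\end{proof}

\subsection{A determinant for the embedded eigenvalues}

We use the regularized determinant $\det_2(I-K)$ of a Hilbert--Schmidt operator $K$, see \cite[Chapter 9]{Simon}. It is holomorphic in $K$, depends only on the nonzero eigenvalues of $K$ counted with algebraic multiplicity, and vanishes exactly when $1$ is an eigenvalue.

\begin{lemma}\label{lem:det}
Let $\alpha_*\in(\frac{p-1}{2},2)$ and $\omega_*>0$. There is a holomorphic function $\mathcal D$ near $(\alpha_*,\omega_*)\in\mathbb C^2$ such that, for real $\alpha$:
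\begin{enumerate}
\item $\mathcal D(\alpha,\omega)\neq0$ if $\im\omega<0$;
\item for real $\omega$, $\mathcal D(\alpha,\omega)=0$ if and only if $i\omega$ is an eigenvalue of $\partial_xL$ in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
m_{\alpha,\omega,\theta}(\xi)=\frac{e^\theta\xi}{e^\theta\xi+e^{(1+\alpha)\theta}\xi|\xi|^\alpha-\omega},\quad
K_{\alpha,\omega,\theta}=m_{\alpha,\omega,\theta}(D)\,pU_{\alpha,\theta}^{p-1}.
\]
The parameters for which the denominator has no real zero form an open set. There the symbol is $O(\la\xi\ra^{-\re\alpha})$, locally uniformly, and belongs to $L^2$. Hence $K$ is a holomorphic family of Hilbert--Schmidt operators.

Fix a small $\vartheta\in(0,\frac\pi6)$. For real $\alpha$ and $\theta\in[0,i\vartheta]$, consider $e^\theta\xi+e^{(1+\alpha)\theta}\xi|\xi|^\alpha$. Its real part is nonpositive for $\xi\leq0$. Its imaginary part is nonnegative for $\xi>0$, and positive if $\theta\neq0$. Therefore
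\[
\mathcal D(\alpha,\omega)={\det}_2(I-K_{\alpha,\omega,i\vartheta})
\]
is holomorphic near $(\alpha_*,\omega_*)$.

Let $\alpha$ be real and $\im\omega<0$. Then $\det_2(I-K_{\alpha,\omega,\theta})$ is holomorphic in $\theta$ near the segment $[0,i\vartheta]$. It is constant for real $\theta$, since these operators are conjugate by dilations. Writing $m_\omega=m_{\alpha,\omega,0}$, we get
\begin{equation}\label{eq:det}
\mathcal D(\alpha,\omega)={\det}_2\big(I-m_\omega(D)V\big)={\det}_2\big(I-V^{1/2}m_\omega(D)V^{1/2}\big).
\end{equation}
The equation $y=m_\omega(D)Vy$ is equivalent to $\partial_xLy=i\omega y$. Thus (1) follows from Lemma \ref{lem:eig}.

Now let $\omega$ be real, and put $\Omega(\xi)=\xi+\xi|\xi|^\alpha$. This function is increasing, and it extends holomorphically near $\xi_0=\Omega^{-1}(\omega)>0$. For small $\tau>0$, let $\xi_\tau$ be the nearby solution of $\Omega(\xi_\tau)=\omega-i\tau$, so that $\im\xi_\tau<0$. Then
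\[
m_{\omega-i\tau}(\xi)=\frac{r_\tau}{\xi-\xi_\tau}+n_\tau(\xi),\quad r_\tau=\frac{\xi_\tau}{\Omega'(\xi_\tau)},
\]
where $n_\tau$ converges in $L^2$ as $\tau\downarrow0$. The first term has the convolution kernel $-ir_\tau e^{i\xi_\tau x}\mathbf 1_{x<0}$, which converges boundedly and pointwise. Let $G\in L^\infty+L^2$ be the limit of the full kernels. Since $V\in L^1\cap L^\infty$, the last operator in \eqref{eq:det} converges in Hilbert--Schmidt norm. So $\mathcal D(\alpha,\omega)=0$ if and only if
\begin{equation}\label{eq:BS}
g=V^{1/2}\,G*(V^{1/2}g)\quad\text{for some }0\neq g\in L^2.
\end{equation}

Assume \eqref{eq:BS}, and put $h=V^{1/2}g\in L^1\cap L^2$ and $y=G*h\in L^\infty$. Then $h=Vy$, and $\hat h\in H^1$ because $\la x\ra V\in L^2$. With the unitary Fourier transform,
\[
0=\im\int V|y|^2=\im\la y,h\ra=\lim_{\tau\downarrow0}\im\int m_{\omega-i\tau}|\hat h|^2=-\pi r_0|\hat h(\xi_0)|^2.
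\]
Hence $\hat h(\xi_0)=0$, and Hardy's inequality gives $m_\omega\hat h\in L^2$. Since $|m_{\omega-i\tau}|\leq|m_\omega|$, dominated convergence yields $\hat y=m_\omega\hat h$. Thus $y$ is an eigenfunction in $L^2$.

Conversely, an eigenfunction $y\in L^2$ satisfies $\hat y=m_\omega\widehat{Vy}$ almost everywhere. The same domination gives $y=G*(Vy)$, so $g=V^{1/2}y$ solves \eqref{eq:BS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}-(2)]
Let $Z'$ be the set of accumulation points of $Z_p$ in $I_p$. It is relatively closed, and $2\notin Z'$ by Lemmas \ref{lem:two} and \ref{lem:closed}. We show that $Z'$ is open. Since $I_p$ is connected, this gives $Z'=\emptyset$ and proves the theorem.

Let $\alpha_*\in Z'$. Choose $\sigma\in\{\pm1\}$ and $\alpha_n\in Z_p$ with $\alpha_n\to\alpha_*$ and $\sigma(\alpha_n-\alpha_*)>0$. By Lemma \ref{lem:closed}, we may assume that $\omega_n\to\omega_*>0$. The function of Lemma \ref{lem:det} satisfies $\mathcal D(\alpha_n,\omega_n)=0$ and $\mathcal D(\alpha_*,\cdot)\not\equiv0$.

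By the Weierstrass preparation theorem and Puiseux's theorem, there is an integer $k\geq1$ such that the zeros of $\mathcal D(\alpha_*+\sigma t^k,\cdot)$ near $\omega_*$ are given by finitely many functions holomorphic near $t=0$. One of them, say $\psi$, is real along a sequence $t_n\downarrow0$. Hence $\psi$ has real Taylor coefficients.

For small $t>0$, the number $\psi(t)$ is then a real zero at $\alpha=\alpha_*+\sigma t^k$. The two numbers $\psi(te^{\pm i\pi/k})$ are complex conjugate zeros at $\alpha=\alpha_*-\sigma t^k$, and Lemma \ref{lem:det}-(1) forces them to be real. By Lemma \ref{lem:det}-(2), $Z_p$ contains a neighborhood of $\alpha_*$. So does $Z'$.
\end{proof}

\section{Estimates for the linearized flow}\label{sec:lin}

From now on $\alpha\in(\frac{p-1}{2},2)\setminus Z_p$. We turn the absence of eigenvalues into a uniform resolvent estimate for localized functions, and then estimate the error made in localizing. Define
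\[
b(f)=\frac{\la f,V'Q'\ra}{\|Q'\|^2},\quad \cA f=\partial_xLf+b(f)Q',\quad P=(1-\partial_x^2)^{-2},\quad \|f\|_Y=\|\la x\ra Pf\|.
\]
Thus $\|Pf\|$ is the norm of $H^{-4}$. We shall use two elementary facts. A Fourier multiplier whose symbol is bounded and has bounded derivative is bounded on $L^2(\la x\ra^2\dd x)$. Also, for smooth $g$,
\begin{equation}\label{eq:leib}
[P^{-1},g]f=\sum_{j\geq1,\ l\geq0,\ j+l\leq4}c_{jl}\,\partial_x^l\big(g^{(j)}f\big),
\end{equation}
with numerical constants $c_{jl}$.

\subsection{The resolvent estimate}

\begin{proposition}\label{prop:res}
There is $C>0$ such that, for all $\omega\in\R$ and all compactly supported $\eta\in L^2(\R;\mathbb C)$,
\begin{equation}\label{eq:res}
\|P\eta\|\leq C\big(\|\cA\eta-i\omega\eta\|_Y+|\la\eta,Q\ra|+|\la\eta,Q'\ra|\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $f=\cA\eta-i\omega\eta$ and $z=P\eta$. The function $z$ belongs to $H^4$, decays exponentially and satisfies
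\[
\partial_xLz-i\omega z=Pf-b(\eta)PQ'-\partial_xP[P^{-1},V]z.
\]
By \eqref{eq:decay} and \eqref{eq:leib},
\[
|b(\eta)|+\big\|\la x\ra\partial_xP[P^{-1},V]z\big\|\leq C\|\la x\ra^{-\alpha}z\|.
\]
On the other hand, Lemma \ref{lem:virial} with $R\to\infty$ gives
\[
-2\re\la\partial_xLz-i\omega z,xz\ra=(1+\alpha)A(z)+B(z)-\int(V-xV')|z|^2.
\]
Combining these relations, we obtain, uniformly in $\omega$,
\begin{equation}\label{eq:apriori}
\|z\|_{H^s}\leq C\|f\|_Y+C\|\la x\ra^{-\alpha}z\|.
\end{equation}

Suppose that \eqref{eq:res} fails. Then there are $\eta_n$ and $\omega_n$ with $\|P\eta_n\|=1$ for which the right-hand side of \eqref{eq:res} tends to zero. By \eqref{eq:apriori}, $z_n=P\eta_n$ is bounded in $H^s$ and $\|\la x\ra^{-\alpha}z_n\|$ stays away from zero. Along a subsequence, therefore, $\eta_n\rightharpoonup\eta\neq0$ in $H^{-4}$, with $\eta\perp Q$ and $\eta\perp Q'$. The equation bounds $\omega_n\eta_n$ in $H^{-7}$, so we may assume that $\omega_n\to\omega\in\R$. Then
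\[
\partial_xL\eta+b(\eta)Q'=i\omega\eta,
\]
and $\eta\in H^\infty$ as in Lemma \ref{lem:eig}.

If $\omega\neq0$, the function $y=\eta-\frac{b(\eta)}{i\omega}Q'$ is nonzero and solves $\partial_xLy=i\omega y$. This contradicts $\alpha\notin Z_p$. If $\omega=0$, then $L\eta=-b(\eta)Q$, so $\eta\in\operatorname{span}\{\Lambda Q,Q'\}$. The orthogonality conditions and \eqref{eq:id} give $\eta=0$, again a contradiction.
\end{proof}

\subsection{A logarithmic cutoff}

The norm $Y$ carries one power of $x$, so an ordinary cutoff would produce an error of order one. We use a slower cutoff. Fix $\zeta\in C^\infty(\R;[0,1])$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. For $0<\gamma<1$, set
\[
\chi(x)=\zeta(\gamma\log\la x\ra),\quad r=e^{2/\gamma}.
\]
Then $\chi=1$ for $\la x\ra\leq e^{1/\gamma}$, $\operatorname{supp}\chi\subset(-r,r)$, and $\la x\ra|\chi^{(j)}|\leq C_j\gamma$ for $j\geq1$.

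\begin{lemma}\label{lem:cut}
For $R\geq2r$ and $f\in L^2$,
\[
\|[\chi,\cA]f\|_Y\leq\big(C\gamma+C_\gamma R^{-1}\big)\|w_R^{1/2}f\|.
\]
\end{lemma}

\begin{proof}
With $S=\partial_x(1+|D|^\alpha)$, we have
\[
[\chi,\cA]f=[\chi,S]f+\chi'Vf+b(f)(\chi-1)Q'+b((1-\chi)f)Q'.
\]
By \eqref{eq:decay}, the last three terms have $Y$-norm at most $C\gamma\|w^{1/2}f\|$. For the first term we write
\begin{equation}\label{eq:split}
P[\chi,S]=[\chi,PS]+P[\chi,P^{-1}]PS.
\end{equation}
The symbol $i\xi(1+|\xi|^\alpha)(1+\xi^2)^{-2}$ of $PS$ is integrable, since $\alpha<2$. Its only singularity is of type $\xi|\xi|^\alpha$ at the origin. Hence $PS$ is convolution with a kernel $k$ satisfying $|k(x)|\leq C\la x\ra^{-2-\alpha}$.

We claim that
\[
\la x\ra|\chi(x)-\chi(y)|\leq C\gamma\la x\ra\Big|\log\frac{\la x\ra}{\la y\ra}\Big|\leq C\gamma|x-y|\log(2+|x-y|).
\]
If $\la y\ra\geq\la x\ra/2$, the second inequality follows from the mean value theorem. Otherwise it follows from $\la x\ra\leq2|x-y|$ and $\la y\ra\geq1$. The kernel of $\la x\ra[\chi,PS]$ is thus bounded by $C\gamma$ times an integrable function of $x-y$. Applying \eqref{eq:leib} to the second term of \eqref{eq:split}, we conclude that
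\[
\|[\chi,S]f_1\|_Y\leq C\gamma\|f_1\|\leq C\gamma\|w_R^{1/2}f\|\quad\text{for }f_1=\mathbf 1_{|x|\leq R}f.
\]
For $f_2=f-f_1$ we have $\chi f_2=0$. Both terms of \eqref{eq:split} then involve only the values of $k*f_2$ on $(-r,r)$. Hence
\[
\|[\chi,S]f_2\|_Y\leq C_\gamma\int_{|y|>R}|y|^{-2-\alpha}|f(y)|\dd y\leq C_\gamma R^{-1}\|w_R^{1/2}f\|.\qedhere
\]
\end{proof}

\section{Asymptotic stability}\label{sec:nonlin}

We decompose the solution, prove the integrated estimate, and deduce convergence from it. Until the last subsection, $u\in C([0,T];H^\infty)$ solves \eqref{eq:kdv} with $T<\infty$, and $\delta=\|u(0)-Q\|_{H^s}$ is small. No constant depends on $T$ or on higher norms of $u$. The mass $B(u)$ and the energy $E(u)=\frac12A(u)-\frac1{p+1}\int u^{p+1}$ are conserved.

\subsection{Modulation}

Write $V_c=pQ_c^{p-1}$ and $\Lambda Q_c=\partial_cQ_c$.

\begin{lemma}\label{lem:mod}
There are $C^1$ functions $c,\rho$ on $[0,T]$ such that $\eps=u(t,\cdot+\rho)-Q_c$ is orthogonal to $Q_c$ and $Q_c'$. With $\mu=\dot\rho-c$, they satisfy
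\begin{equation}\label{eq:mod}
\|\eps\|_{H^s}+|c-1|\leq C\delta,\quad |\dot c|\leq C\cN_1(\eps),\quad |\mu-b(\eps)|\leq C\delta\,\cN_1(\eps)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\la Q,\Lambda Q\ra\neq0$, the implicit function theorem gives the decomposition as long as $u(t)$ remains near the translates of $Q$. The first bound is the usual orbital stability estimate \cite{W87}, whose proof we recall.

Let $c_0=c(0)$. Conservation of $B(u)=B(Q_c)+B(\eps)$ gives $|c-c_0|\leq C(\|\eps\|^2+\delta^2)$. The conserved functional $W=E+\frac{c_0}{2}B$ satisfies $W'(Q_c)=(c_0-c)Q_c$. This is orthogonal to $\eps$, and it also gives $W(Q_c)-W(Q_{c_0})=O((c-c_0)^2)$. Expanding $W(Q_c+\eps)$, we obtain
\[
\fq(\eps)\leq C\delta^2+C(c-c_0)^2+C\big(\delta+|c-1|+\|\eps\|_{H^s}\big)\|\eps\|_{H^s}^2.
\]
Lemma \ref{lem:index} and a continuity argument give the first bound on all of $[0,T]$.

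Set $F=(Q_c+\eps)^p-Q_c^p-V_c\eps$, so that $|F|\leq C(\eps^2+|\eps|^p)$. Then
\begin{equation}\label{eq:eps}
\partial_t\eps=\partial_x\big(|D|^\alpha\eps+\dot\rho\,\eps-V_c\eps-F\big)+\mu Q_c'-\dot c\,\Lambda Q_c.
\end{equation}
Differentiating the orthogonality conditions and using the rescaled form of \eqref{eq:id}, we find
\begin{equation}\label{eq:ode}
\begin{aligned}
\dot c\,\la Q_c-\eps,\Lambda Q_c\ra&=\la F,Q_c'\ra,\\
\mu\big(\|Q_c'\|^2-\la\eps,Q_c''\ra\big)&=\la\eps,V_c'Q_c'\ra-\la F,Q_c''\ra-\dot c\,\la\eps,(\Lambda Q_c)'\ra.
\end{aligned}
\end{equation}
By \eqref{eq:sob}, $\int w|F|\leq C\cN_1(\eps)\leq C\delta\,\cN_1(\eps)^{1/2}$. By \eqref{eq:decay}, $|V_c'Q_c'-V'Q'|\leq C\delta w$. The other two bounds follow.
\end{proof}

We also record a weighted mass identity. Let $\psi(t,x)=\varphi(x-\sigma(t))$, where $\varphi'=w_R$ and $\sigma\in C^1$. From \eqref{eq:eps},
\begin{equation}\label{eq:mass}
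\frac{\mathrm d}{\mathrm dt}\int\psi\eps^2
=2\int\psi\eps\,\partial_x|D|^\alpha\eps-(\dot\rho+\dot\sigma)\int\psi_x\eps^2+\frac{2p}{p+1}\int\psi_x\eps^{p+1}+\mathcal S,
\end{equation}
where the terms containing the solitary wave are
\[
\mathcal S=\sum_{k=1}^{p-1}\binom pk\frac{2}{k+1}\int\big(k\psi_xQ_c^{p-k}-\psi\,(Q_c^{p-k})'\big)\eps^{k+1}
+2\int\psi\,(\mu Q_c'-\dot c\,\Lambda Q_c)\,\eps.
\]

\subsection{The integrated estimate}

\begin{proposition}\label{prop:int}
If $\delta$ is sufficiently small, then $\int_0^T\cN_1(\eps)\dd t\leq C\delta^2$.
\end{proposition}

\begin{proof}
The parameters are chosen in the order $\gamma$, $R$, $\delta$. Let $\eta=\chi\eps$.

\emph{Step 1: the large scale.} Take $\psi=\varphi_R$ in \eqref{eq:mass}. Then $|\psi|\leq|x|$ and $0<\psi_x\leq1$. By \eqref{eq:decay}, $|\psi Q_c'|\leq Cw$ and $\|\psi\Lambda Q_c\|\leq C$, uniformly in $R$. The last bound uses $\alpha>\frac12$. Hence \eqref{eq:sob} and \eqref{eq:mod} give
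\[
|\mathcal S|+\int w_R|\eps|^{p+1}\leq C\int w\eps^2+C\delta\,\cN_R(\eps).
\]
Since $\dot\rho\geq\frac12$, estimate \eqref{eq:smooth} yields, for large $R$ and small $\delta$,
\begin{equation}\label{eq:large}
\frac{\mathrm d}{\mathrm dt}\int\varphi_R\eps^2\leq-\frac{\kappa_1}{4}\cN_R(\eps)+C\int w\eps^2,
\end{equation}
with $C$ independent of $R$.

Given $\lambda>0$, choose an integer $n_0$ such that $w\leq\lambda w_R$ for $|x|\geq n_0$ and $R\geq n_0$. Assume that $\gamma$ is so small that $\chi=1$ on $(-n_0,n_0)$. On each unit interval $I=(n,n+1)\subset(-n_0,n_0)$, compactness of the embedding $H^s(I)\subset L^2(I)$ gives
\[
\|\eps\|_{L^2(I)}^2\leq\lambda\|\eps\|_{H^s(I)}^2+C_\lambda\|\eps\|_{H^{-4}(I)}^2
\leq\lambda\|\eps\|_{H^s(I)}^2+C_\lambda\|P\eta\|^2.
\]
Thus $\int w\eps^2\leq C\lambda\,\cN_R(\eps)+C_\lambda\|P\eta\|^2$. We fix $\lambda$ small and integrate \eqref{eq:large}. Since $\varphi_R$ is bounded,
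\begin{equation}\label{eq:step1}
\int_0^T\cN_R(\eps)\dd t\leq C_R\delta^2+C_*\int_0^T\|P\eta\|^2\dd t,
\end{equation}
where $C_*$ is independent of $\gamma$ and $R$.

\emph{Step 2: the localized equation.} By \eqref{eq:eps}, $\partial_t\eta=\cA\eta+f$, where
\begin{gather*}
f=[\chi,\cA]\eps+\chi(\partial_xg_1+g_2),\\
g_1=(\dot\rho-1)\eps-(V_c-V)\eps-F,\quad g_2=\mu Q_c'-b(\eps)Q'-\dot c\,\Lambda Q_c.
\end{gather*}
By \eqref{eq:sob} and \eqref{eq:mod}, the norms of $g_1$ and $g_2$ in $L^1(-r,r)$ are at most $C_\gamma\delta\,\cN_1(\eps)^{1/2}$. The kernel of $P$ and its derivative are bounded and decay exponentially, so $\|\chi(\partial_xg_1+g_2)\|_Y$ obeys the same bound. Furthermore, since $\eps\perp Q_c$,
\[
\la\eta,Q\ra=\la\eps,\chi(Q-Q_c)\ra+\la\eps,(\chi-1)Q_c\ra,
\]
and the analogous identity holds for $Q'$. Together with Lemma \ref{lem:cut} and \eqref{eq:decay}, this gives
\begin{equation}\label{eq:err}
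\|f\|_Y+|\la\eta,Q\ra|+|\la\eta,Q'\ra|\leq\epsilon_*\,\cN_R(\eps)^{1/2},\quad
\epsilon_*=C\gamma+C_\gamma(R^{-1}+\delta).
\end{equation}

\emph{Step 3: absorption.} Let $\vartheta(t)=\max\{0,\min\{1,t,T-t\}\}$. Then
\[
(\partial_t-\cA)(\vartheta\eta)=\vartheta f+\vartheta'\eta\quad\text{on }\R\times\R.
\]
The Fourier transform of $\vartheta\eta$ in time is supported in $|x|\leq r$ at each frequency, so Proposition \ref{prop:res} applies to it. By Plancherel's theorem, \eqref{eq:err} and $\|\eta\|_Y\leq C_\gamma\delta$,
\[
\int_0^T\|P\eta\|^2\dd t\leq C_\gamma\delta^2+C\epsilon_*^2\int_0^T\cN_R(\eps)\dd t.
\]
Here the two end intervals, on which $\vartheta<1$, contribute only to the first term. We choose $\gamma$ small, then $R$ large, then $\delta$ small, so that $C_*C\epsilon_*^2\leq\frac12$. Inserting the last estimate in \eqref{eq:step1} and using $\cN_1\leq\cN_R$ completes the proof.
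\end{proof}

The next lemma carries this local information to a half-line.

\begin{lemma}\label{lem:mono}
Let $\beta\in(0,1)$. There are $R\geq1$ and $\delta_\beta>0$ such that the following holds if $\delta\leq\delta_\beta$. Set $\Phi(x)=\int_{-\infty}^xw_R$ and, for $x_0\in\R$,
\[
\mathcal K_{x_0}(t)=\int\Phi\Big(x+\rho(t)-x_0-\frac{\beta t}{2}\Big)\eps(t,x)^2\dd x.
\]
Then, with a constant independent of $x_0$,
\begin{equation}\label{eq:mono}
\mathcal K_{x_0}(t)\leq\mathcal K_{x_0}(t_0)+C_\beta\int_{t_0}^t\cN_1(\eps)\dd t'\quad\text{for }0\leq t_0\leq t\leq T.
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{eq:mass} with $\varphi=\Phi$ and $\sigma=x_0+\frac{\beta t}{2}-\rho$, so that $\dot\rho+\dot\sigma=\frac\beta2$. Fix $R\geq R_{\beta/2}$. Applying \eqref{eq:smooth} and \eqref{eq:sob} to $\eps(t,\cdot+\sigma)$ shows that the sum of the first three terms on the right-hand side is nonpositive for small $\delta$. Since $\psi$ and $\psi_x$ are bounded, \eqref{eq:sob}, \eqref{eq:decay} and \eqref{eq:mod} give $|\mathcal S|\leq C_\beta\cN_1(\eps)$.
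\end{proof}

\subsection{Convergence to a solitary wave}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be admissible, and apply the preceding results to smooth approximations on $[0,T']$, $T'<T$. The parameters $c$ and $\rho$ depend continuously on the solution in $C([0,T'];H^s)$, and so do all the coefficients in \eqref{eq:ode}. Hence the limiting parameters are of class $C^1$. Relations \eqref{eq:mod}--\eqref{eq:ode}, Proposition \ref{prop:int} and \eqref{eq:mono} hold for $u$, with \eqref{eq:eps} understood in distributions. Letting $T'\to T$ proves \eqref{eq:main}.

Assume that $T=\infty$. Since $\dot c$ is integrable, $c(t)$ converges to some $c_+>0$. For $h\in C_c^\infty$, the function $t\mapsto\la\eps(t),h\ra$ is square integrable by \eqref{eq:main} and Lipschitz by \eqref{eq:eps}. It therefore tends to zero. Thus $\eps(t)\rightharpoonup0$ in $H^s$, which is the first assertion in \eqref{eq:conv}. By local compactness, $\int w(|\eps|+|\eps|^p)\to0$. Then \eqref{eq:ode} gives $\mu(t)\to0$, that is, $\dot\rho(t)\to c_+$.

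Finally, let $\lambda>0$. By Proposition \ref{prop:int}, we can choose $t_0$ with $C_\beta\int_{t_0}^\infty\cN_1(\eps)\dd t\leq\lambda$. By dominated convergence, we can then choose $x_0$ so large that $\mathcal K_{x_0}(t_0)\leq\lambda$. For $t\geq t_0$ with $\frac{\beta t}{2}\geq x_0$, inequality \eqref{eq:mono} gives
\[
\Phi(0)\int_{x>\beta t}\big|u(t,x)-Q_{c(t)}(x-\rho(t))\big|^2\dd x\leq\mathcal K_{x_0}(t)\leq2\lambda.
\]
Since $Q_{c(t)}\to Q_{c_+}$ in $L^2$, the second assertion in \eqref{eq:conv} follows.
\end{proof}

\end{document}
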